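# Conjunctive Queries in OWL DL: Undecidable in General, Ackermann-Complete for Simple Roles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that conjunctive query entailment over arbitrary models is undecidable for the description logic SHOIF, and hence for OWL 1 DL and OWL 2 DL. This holds for a fixed ontology and a fixed query. For queries that use only simple roles, the problem was known to be decidable, with no upper bound on its complexity. We show that it is Ackermann-complete for every logic between ALCOIF and SROIQ, and coNP-complete in data complexity.

## 1. Introduction

Rudolph, Krötzsch and Hitzler [15] compile SHIQb_s knowledge bases into disjunctive Datalog. Their method answers conjunctive queries (CQs) whose variables range over named individuals, and they leave nominals and role chains to future work. The ultimate target of this line of research is to answer arbitrary CQs over SHOIQ and SROIQ, the logics behind OWL DL. Whether this is possible has been a long-standing open problem.

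### Best previous results

- CQ entailment is decidable when one of nominals, inverse roles and counting is absent. This covers SHIQ [3], SHOQ [4], and SRIQ, SROQ and SROI [1].
- With all three present, Rudolph and Glimm [14] proved decidability for ALCHOIQb, and thus for SHOIQ when the query uses only *simple* roles. Their proof combines two semi-decision procedures and gives no complexity bound.
- The best lower bound was coN2ExpTime-hardness for ALCOIF, due to Glimm, Kazakov and Lutz [5].
- Undecidability was known when the ontology can use transitive *closure* [10], and when only *finite* models are admitted [13]. Both settings go beyond first-order semantics.
- Data complexity was known to be coNP-complete in several cases that omit one of the three features [3, 9, 11].

### New results

**Theorem A.** There are a fixed SHOIF ontology $\mathcal O$ and a fixed Boolean CQ $q$ such that the set of ABoxes $\mathcal A$ with $(\mathcal O,\mathcal A)\models q$ is $\Sigma^0_1$-complete. The ontology has one nominal, one functional role, one transitive role and one role inclusion.

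So CQ entailment is undecidable for SHOIN (OWL 1 DL), SHOIQ and SROIQ (OWL 2 DL). Moreover, $(\mathcal O,q)$ cannot be rewritten into disjunctive Datalog, or into any language with decidable evaluation.

**Theorem B.** For every logic that contains ALCOIF and is contained in SROIQ or ALCHOIQb, entailment of CQs, and of unions of CQs, over simple roles is ACKERMANN-complete. Hardness holds with one nominal and one functional role.

In particular, the problem shown decidable in [14] has no primitive recursive algorithm.

**Theorem C.** The problems of Theorem B are coNP-complete in data complexity.

### The idea of the lower bounds

In a countermodel, the query acts as a forbidden pattern. A forbidden pattern cannot directly say that two elements are equal. Suppose, however, that a positive formula $\prec$ relates an element $c$, in one direction or the other, to every other element of its class. Then forbidding $y\prec y'$ and $y'\prec y$ forces $y=y'$ whenever one of the two is $c$.

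A nominal can be given this property. We then use the equalities it yields to pass the property along a functional chain. By compactness, we cannot exclude nonstandard elements from an infinite chain. The induction instead prevents them from being mistaken for standard ones.

## 2. Preliminaries

We use standard description logic syntax and semantics [14]. An *ontology* is a finite set of concept and role axioms. An *ABox* is a finite set of facts $A(a)$ and $r(a,b)$.

ALCOIF extends ALC with nominals $\{o\}$, inverse roles $r^-$ and functionality axioms $\mathrm{func}(f)$. SHOIF adds role inclusions and transitivity axioms. There, a role is *simple* if it has no transitive subrole, and functional roles must be simple. For SROIQ we use the usual notion of simple role.

Queries are Boolean and constant-free. This loses nothing, since an individual in a query can be marked by a fresh concept name in the ABox. A *UCQ* is a finite set of CQs, read disjunctively. A *countermodel* is a model, finite or infinite, in which the query has no match. All results hold with or without the unique name assumption.

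Define
$$F_0(x)=x+1,\qquad F_{k+1}(x)=F_k^{\,x+1}(x),\qquad \mathrm{Ack}(n)=F_n(n),$$
where the exponent denotes iteration. ACKERMANN is the class of problems decidable in time $\mathrm{Ack}(p(n))$ for some primitive recursive $p$. Hardness refers to primitive recursive many-one reductions [17].

The value $F_k(x)$ is monotone in $k$ and $x$, and every primitive recursive function is eventually bounded by some $F_c$. Since $F_c(\mathrm{Ack}(m))\le \mathrm{Ack}(m+1)$ for $m>c$, a primitive recursive function of $\mathrm{Ack}(p(n))$ again has a bound of that form.

For the lower bounds it suffices to use UCQs, by the following gadget of a familiar kind.

**Lemma 1.** Let $\mathcal O$ be a SHOIF ontology whose only nominal is $o$, and let $Q$ be a UCQ. One can compute an ontology $\mathcal O'$, a CQ $q'$ and a map $\mathcal A\mapsto\mathcal A'$ on ABoxes over the signature of $\mathcal O$ and $Q$ such that
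$$(\mathcal O,\mathcal A)\models Q\iff(\mathcal O',\mathcal A')\models q'.$$
No nominals, functionality axioms or role axioms are added.

*Proof.* Let $Q=\{q_1,\dots,q_m\}$, with pairwise disjoint sets of variables. Take a fresh concept name $M$, fresh roles $\ell,e_1,\dots,e_m$ and fresh individuals $*,b_1,\dots,b_m$.

To obtain $\mathcal O'$, replace each inclusion $X\sqsubseteq Y$ between concepts by $M\sqcap X\sqsubseteq Y$. Add $M\sqsubseteq\exists\ell.\{o\}$, and add $M\sqsubseteq\forall r.M\sqcap\forall r^-.M$ for each old role name $r$.

To obtain $\mathcal A'$, add:

- $M(a)$ for $a=o$ and for each individual $a$ of $\mathcal A$;
- $\ell(*,*)$, and $A(*)$ and $r(*,*)$ for all old concept names $A$ and role names $r$;
- $e_i(b_i,o)$ for all $i$, and $e_j(b_i,*)$ for all $j\ne i$.

Let $q'$ be the existential closure of
$$\bigwedge_{i=1}^m\Big(e_i(w,y_i)\wedge q_i\wedge\bigwedge_{x\in\mathrm{var}(q_i)}\ell(x,y_i)\Big),$$
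where $q_i$ stands for its conjunction of atoms.

Suppose $(\mathcal O,\mathcal A)\models Q$. In a model of $(\mathcal O',\mathcal A')$, the restriction to $M$ is a model of $(\mathcal O,\mathcal A)$, so some $q_i$ matches inside $M$. Send $w$ to $b_i$, $y_i$ to $o$, and all remaining variables to $*$. This is a match of $q'$.

Conversely, take a countermodel for $Q$ with domain $\Delta$. Add $*,b_1,\dots,b_m$ as new elements with exactly the facts listed above. Put $M=\Delta$ and add $\Delta\times\{o\}$ to $\ell$. The result is a model of $(\mathcal O',\mathcal A')$. A match of $q'$ would send $w$ to some $b_i$, hence $y_i$ to $o$, and hence all variables of $q_i$ into $\Delta$. This is impossible. ∎

## 3. Rulers

Both lower bounds use the *base axioms*
$$\{o\}\sqsubseteq C,\qquad C\sqsubseteq\forall f.C,\qquad C\sqsubseteq\{o\}\sqcup\exists f^-.C,\qquad\mathrm{func}(f).$$
In a model of these axioms, put $c_0=o$, and let $c_{i+1}$ be the $f$-successor of $c_i$ if it has one. Put
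$$D_i=C\setminus\{c_0,\dots,c_i\}.$$
We do not assume that the $c_i$ are distinct or that they exhaust $C$.

Fix a positive existential formula $x\prec y$. We call $c_i$ **anchored** if $c_i\prec d$ holds for every $d\in D_i$.

To *forbid* a positive existential formula means to write its existential closure as a UCQ and add the disjuncts to the query. To impose the **soft equation** $\varphi\Rightarrow y\doteq y'$ means to forbid both
$$\varphi\wedge y\prec y'\qquad\text{and}\qquad\varphi\wedge y'\prec y.$$
If $\prec$ is irreflexive in a structure and $\varphi$ implies $y=y'$ there, then neither formula has a match. Part (b) of the next lemma is a partial converse.

**Lemma 2.** The following hold in every countermodel that satisfies the base axioms.

(a) If $c_{i+1}$ exists, then each $d\in D_{i+1}$ has an $f$-predecessor in $D_i$.

(b) Let $c_0,\dots,c_i$ be anchored, and let $\varphi\Rightarrow y\doteq y'$ be imposed. Suppose an assignment satisfies $\varphi$, sends one of $y,y'$ into $\{c_0,\dots,c_i\}$, and sends the other into $C$. Then it sends both to the same element.

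*Proof.* (a) Since $d\neq o$, it has a predecessor $e\in C$. If $e=c_j$ with $j\le i$, then $d=c_{j+1}$ by functionality, contradicting $d\in D_{i+1}$.

(b) Suppose the two values differ. Let $j\le i$ be least such that $c_j$ is one of them. The other value $d$ then lies in $D_j$. So $c_j\prec d$, which gives a forbidden match. ∎

For $N\in\mathbb N\cup\{\infty\}$, write $[N]=\{i\in\mathbb N: i\le N\}$.

**Definition.** A **ruler of length $N$** consists of an ontology containing the base axioms, a UCQ, and a formula $\prec$, such that:

- **(R1)** In every countermodel, $c_i$ exists and is anchored for all $i\in[N]$.
- **(R2)** In some countermodel, called the *intended* one, $C=[N]$, $o=0$, $f$ is the successor relation on $[N]$, and $\prec$ is irreflexive.

A ruler lets us simulate deterministic counter machines. Each non-halting state $\sigma$ of such a machine has one instruction, of one of two forms:

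- increment counter $j$ and go to $\sigma'$;
- if counter $j$ is zero, go to $\sigma'$, and otherwise decrement it and go to $\sigma''$.

On input $n$, counter 1 starts at $n$ and the other counters start at 0. Let $\mathcal A_n$ be the following ABox, where $a_0=o$:
$$f(a_i,a_{i+1})\ \ (i<n),\qquad S_{\rm start}(a_n),\qquad r_1(a_n,a_n),\qquad r_j(a_n,o)\ \ (j>1).$$

**Lemma 3.** Given a ruler of length $N$ and a counter machine $P$, one can add, in elementary time, concept inclusions and CQs to obtain $\mathcal O_P$ and $Q_P$ such that, for all $n\in[N]$,
$$(\mathcal O_P,\mathcal A_n)\models Q_P\iff P\text{ halts on input }n\text{ within }N-n\text{ steps}.$$
For $N=\infty$, the right side just says that $P$ halts on $n$.

*Proof.* We use fresh concept names $S_\sigma,\mathit{Keep}_j,\mathit{Inc}_j,\mathit{Dec}_j$ and fresh roles $r_j$. Let $U_j$ be the conjunction of all $\mathit{Keep}_l$ with $l\neq j$.

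Add $C\sqsubseteq\exists r_j.C$ for every counter $j$. For an increment instruction, add
$$S_\sigma\sqsubseteq \mathit{Inc}_j\sqcap U_j\sqcap\forall f.S_{\sigma'}.$$
For a test instruction, add
$$S_\sigma\sqcap\exists r_j.\{o\}\sqsubseteq \mathit{Keep}_j\sqcap U_j\sqcap\forall f.S_{\sigma'},$$
$$S_\sigma\sqcap\exists r_j.\exists f^-.\top\sqsubseteq \mathit{Dec}_j\sqcap U_j\sqcap\forall f.S_{\sigma''}.$$
Forbid $S_{\rm halt}(x)$. Writing $\theta_j$ for $f(x,x')\wedge r_j(x,y)\wedge r_j(x',y')$, impose
$$\begin{aligned}
\theta_j\wedge \mathit{Keep}_j(x)&\Rightarrow y\doteq y',\\
\theta_j\wedge \mathit{Inc}_j(x)\wedge f(y,u)&\Rightarrow u\doteq y',\\
\theta_j\wedge \mathit{Dec}_j(x)\wedge f(u,y)&\Rightarrow u\doteq y'.
\end{aligned}$$

Say that the computation starts at time $n$. Then every counter value at time $i$ is at most $i$.

Suppose $P$ halts by time $N$ and there is a countermodel. We claim that if the configuration at time $i$ is $(\sigma,v_1,v_2,\dots)$, then $S_\sigma(c_i)$ holds and $r_j(c_i,c_{v_j})$ holds for all $j$. For $i=n$ this follows from the ABox, since $a_n=c_n$ by functionality.

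For the induction step, the axioms put $c_{i+1}$ into the concept of the next state. They also put $c_i$ into the appropriate concept $\mathit{Keep}_j$, $\mathit{Inc}_j$ or $\mathit{Dec}_j$ for each $j$. The element $c_{i+1}$ has an $r_j$-successor in $C$. By (R1) and Lemma 2(b), this successor is $c_{v'_j}$, where $v'_j\le i+1$ is the new value of counter $j$. This proves the claim. So $S_{\rm halt}$ is nonempty, a contradiction.

Now suppose $P$ does not halt by time $N$. Expand the intended countermodel of the ruler, with $a_i=i$. For $i\ge n$, let the new concepts and roles at $i$ describe exactly the configuration and the operation at time $i$. For $i<n$, let each $r_j$ point from $i$ to 0, and let $i$ belong to no new concept. All axioms hold and $S_{\rm halt}$ is empty. The soft equations hold as true equations, and $\prec$ is irreflexive. So this is a countermodel. ∎

## 4. An infinite ruler: proof of Theorem A

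Each element of $C$ other than $o$ gets a *row*, which is an $s$-path of cells. The cells in the row of $c_m$ are meant to point to $c_0,\dots,c_{m-1}$. The concept $Z$ marks cells, and $L$ marks last cells.

Add to the base axioms:
$$C\sqsubseteq\exists f.\top,\qquad s\sqsubseteq t,\qquad \mathrm{trans}(t),$$
$$C\sqsubseteq\{o\}\sqcup\exists s.(Z\sqcap\exists p.\{o\}),\tag{1}$$
$$Z\sqsubseteq L\sqcup\exists s.(Z\sqcap\exists p.\exists f^-.C).\tag{2}$$
Define
$$x\prec y\ :=\ \exists z\,\big(t(y,z)\wedge Z(z)\wedge p(z,x)\big).$$
Forbid
$$f(e,d)\wedge t(d,z)\wedge L(z)\wedge p(z,x)\wedge x\prec e,\tag{3}$$
and impose
$$s(z,z')\wedge p(z,x)\wedge p(z',y')\wedge f(y,y')\Rightarrow x\doteq y.\tag{4}$$

Informally, (3) says that a row cannot end at a value that occurs in the preceding row. Equation (4) says that consecutive cells hold consecutive values.

**Lemma 4.** This is a ruler of length $\infty$.

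*Proof.* **(R1).** All $c_i$ exist, and $c_0$ is anchored by (1) and $s\sqsubseteq t$. Suppose $c_0,\dots,c_i$ are anchored, and let $d\in D_{i+1}$.

1. Since $d\in D_i$, there is $z\in Z$ with $t(d,z)$ and $p(z,c_i)$.
2. By Lemma 2(a), $d$ has an $f$-predecessor $e\in D_i$. Hence $c_i\prec e$.
3. Since (3) has no match, $z\notin L$.
4. By (2), there are $z'\in Z$, $y'$ and $y\in C$ with $s(z,z')$, $p(z',y')$ and $f(y,y')$.
5. By (4) and Lemma 2(b), $y=c_i$. By functionality, $y'=c_{i+1}$.
6. From $t(d,z)$ and $s(z,z')$ we get $t(d,z')$. Hence $c_{i+1}\prec d$.

So $c_{i+1}$ is anchored.

**(R2).** Take the domain $\mathbb N\cup Z$, where $Z=\{z_{m,j}:0\le j<m\}$. Interpret $C$, $o$ and $f$ as in (R2). Let $s$ consist of the paths
$$m\to z_{m,0}\to\dots\to z_{m,m-1}\qquad(m\ge1),$$
and let $t$ be the transitive closure of $s$. Let $p$ map $z_{m,j}$ to $j$, and put $L=\{z_{m,m-1}:m\geq 1\}$. All axioms hold.

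If $x\prec y$ then $x\in\mathbb N$, and on $\mathbb N$ the relation $\prec$ equals $<$. So $\prec$ is irreflexive. Equation (4) holds as a true equation. A match of (3) would have $d=m$ and $x=e=m-1$ for some $m$, contradicting $x\prec e$. ∎

**Proof of Theorem A.** Fix a counter machine with a $\Sigma^0_1$-complete halting set [8]. Apply Lemma 3 to it and to the ruler of Lemma 4, and then apply Lemma 1. Only the ABox depends on the machine's input. The role $f$ is simple, so the ontology is in SHOIF. Membership in $\Sigma^0_1$ holds because the problem is a case of first-order entailment. ∎

## 5. A ruler of Ackermannian length in ALCOIF

Without transitivity, a query cannot look along a whole row. We instead give each element an address of $k$ digits, each of which points to an earlier element. Digits are compared through a table, which grows as more elements become anchored.

### 5.1 Addresses

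Fix $k\geq1$. Define tuples $\tau_2,\tau_3,\ldots\in\mathbb N^k$ as follows. Start with $\tau_2=(1,\dots,1)$. If $\tau_i\neq(0,\dots,0)$, let $w$ be its last nonzero position, and put
$$\tau_{i+1}=(\tau_i[1],\dots,\tau_i[w-1],\ \tau_i[w]-1,\ i,\dots,i).$$
The sequence decreases lexicographically, so it ends with some $\tau_N=(0,\dots,0)$. All entries of $\tau_i$ are smaller than $i$. We write $\tau{\restriction}v$ for the first $v$ entries of $\tau$.

**Lemma 5.**

(a) $N=F_k(1)$.

(b) If $0\le v<k$ and $e=\tau_i[v+1]\geq2$, then $\tau_e{\restriction}v>_{\rm lex}\tau_i{\restriction}v$. For $v=0$ this means that $\tau_i[1]\geq2$ never occurs.

*Proof.* A *$v$-block* is a maximal interval of indices on which $\tau_i{\restriction}v$ is constant. If a $v$-block starts at $b+1$, then all entries of $\tau_{b+1}$ after position $v$ equal $b$. For $v<k$, entry $v+1$ takes the successive values $b,b-1,\dots,0$ within the block.

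For (b), let $i$ lie in this block. Then $e\le b$, so $e$ lies in an earlier $v$-block.

For (a), we show that a $(k-r)$-block starting at $b+1$ ends at $F_r(b)$. For $r=0$ the block is a single index. A $(k-r-1)$-block starting at $b+1$ consists of $b+1$ consecutive $(k-r)$-blocks. By induction it ends at $F_r^{\,b+1}(b)=F_{r+1}(b)$. Now take $r=k$ and $b=1$. ∎

### 5.2 The ontology and the query

The concept $B$ marks elements that have an address, and the roles $p_1,\dots,p_k$ hold the digits. The concept $W_w$ says that $w$ is the last nonzero position, and $W_0$ marks $c_1$. The concept $Z$ marks table cells, which have pointers $\mathit{lo}$ and $\mathit{hi}$.

Add to the base axioms:
$$\{o\}\sqsubseteq \mathit{Zero}\sqcap\exists f.W_0,\qquad C\sqsubseteq\{o\}\sqcup\exists f^-.\{o\}\sqcup B,$$
$$B\sqsubseteq\exists p_v.C\quad(1\le v\le k),\qquad W_w\sqsubseteq\exists f.B\quad(0\le w\le k),$$
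$$\exists p_w.\exists f^-.\top\ \sqcap\ \exists p_{w+1}.\{o\}\sqcap\dots\sqcap\exists p_k.\{o\}\ \sqsubseteq\ W_w\quad(1\le w\le k),$$
$$C\sqcup Z\sqsubseteq\exists \mathit{lo}.C\sqcap\exists \mathit{hi}.C,\qquad \exists \mathit{lo}.\exists f^-.\top\sqsubseteq\exists s.Z.$$

For $0\le v\le k$, define the following formulas. An empty conjunction is true and an empty disjunction is false.
$$\begin{aligned}
\mathrm{Lt}(x,y)&:=\exists z\,(Z(z)\wedge \mathit{lo}(z,x)\wedge \mathit{hi}(z,y)),\\
x=_v y&:=\textstyle\bigwedge_{1\le u\le v}\exists z\,(p_u(x,z)\wedge p_u(y,z)),\\
x<_v y&:=\textstyle\bigvee_{1\le u\le v}\big(x=_{u-1}y\wedge\exists x'y'\,(p_u(x,x')\wedge p_u(y,y')\wedge \mathrm{Lt}(x',y'))\big),\\
x\le_v y&:=x<_v y\ \vee\ x=_v y,\\
x\prec y&:=(\mathit{Zero}(x)\wedge\exists z\,f(z,y))\ \vee\ (W_0(x)\wedge B(y))\ \vee\ y<_k x.
\end{aligned}$$

Impose the *table equations*
$$C(x)\wedge \mathit{lo}(x,y)\Rightarrow x\doteq y,\qquad C(x)\wedge \mathit{hi}(x,y)\Rightarrow x\doteq y,$$
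$$s(z,z')\wedge \mathit{hi}(z,y)\wedge \mathit{hi}(z',y')\Rightarrow y\doteq y',$$
$$s(z,z')\wedge \mathit{lo}(z,x)\wedge f(y,x)\wedge \mathit{lo}(z',y')\Rightarrow y\doteq y'.$$

For $0\le w\le k$ and $1\le v\le k$, write $\theta$ for $W_w(x)\wedge f(x,x')\wedge p_v(x',y')$, and impose the *digit equation*
$$\begin{aligned}
\theta\wedge p_v(x,y)&\Rightarrow y\doteq y'&&\text{if }v<w,\\
\theta\wedge p_v(x,u)\wedge f(y,u)&\Rightarrow y\doteq y'&&\text{if }v=w,\\
\theta&\Rightarrow x\doteq y'&&\text{if }v>w.
\end{aligned}$$

Finally, forbid
$$p_{v+1}(d,e)\wedge B(e)\wedge e\le_v d\qquad(0\le v<k),\tag{5}$$
$$f(e,d)\wedge e\le_k d.\tag{6}$$

The ontology is in ALCOIF. Both it and the UCQ have size polynomial in $k$.

### 5.3 Correctness

**Lemma 6.** This is a ruler of length $N=F_k(1)$.

*Proof of (R2).* Take the pairs $(j,l)$ with $0\le j\le l\le N$, and identify $(l,l)$ with the number $l$. Interpret $C$, $o$ and $f$ as in (R2), and the other symbols as follows:

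- $Z$ consists of the pairs with $j<l$.
- The roles $\mathit{lo}$ and $\mathit{hi}$ map $(j,l)$ to $j$ and to $l$, respectively.
- The role $s$ maps $(j+1,l)$ to $(j,l)$.
- $\mathit{Zero}=\{0\}$, $W_0=\{1\}$ and $B=\{2,\dots,N\}$.
- For $i\in B$, the role $p_v$ maps $i$ to $\tau_i[v]$.
- For $w\ge1$, $W_w$ consists of those $i\in B$ for which $w$ is the last nonzero position of $\tau_i$.

All axioms hold. The formula $\mathrm{Lt}$ defines $<$ on $[N]$, so $<_v$ compares the first $v$ digits of addresses lexicographically. Hence $\prec$ is irreflexive. All soft equations hold as true equations. Pattern (5) has no match by Lemma 5(b). Pattern (6) has no match because addresses strictly decrease.

*Proof of (R1).* Fix a countermodel.

**Table claim.** If $c_0,\dots,c_i$ are anchored, then $\mathrm{Lt}(c_j,c_l)$ holds for all $j<l\le i$.

By the first two table equations and Lemma 2(b), the element $z_l:=c_l$ has $c_l$ as a $\mathit{lo}$-successor and as a $\mathit{hi}$-successor. Suppose $z_{j+1}$ has $\mathit{lo}$-successor $c_{j+1}$ and $\mathit{hi}$-successor $c_l$. By the axioms, it has an $s$-successor $z_j\in Z$, which has a $\mathit{lo}$-successor and a $\mathit{hi}$-successor in $C$. By the other two table equations and Lemma 2(b), these are $c_j$ and $c_l$. The claim follows by downward induction on $j$.

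For $\alpha\in\mathbb N^v$, we use the following terms:

- $d$ *matches* $\alpha$ if $p_u(d,c_{\alpha[u]})$ holds for all $1\le u\le v$.
- $d$ is *below* $\alpha$ if it matches $(\alpha[1],\dots,\alpha[u-1],j)$ for some $u\le v$ and $j<\alpha[u]$.

The table claim has the following consequence.

> **(∗)** Suppose $c_0,\dots,c_i$ are anchored, all entries of $\alpha\in\mathbb N^v$ are at most $i$, and $d$ matches $\alpha$. If $e$ is below $\alpha$, then $e<_v d$. If $e$ matches $\alpha$, then $e=_v d$.

We prove the following statement by induction on $i$, for $1\le i\le N$.

> **I(i).** The elements $c_0,\dots,c_i$ exist and are anchored. If $i\geq2$, then $c_i$ matches $\tau_i$ and every $d\in D_i$ is below $\tau_i$.

For $i=1$, the axioms give $c_0\in \mathit{Zero}$ and $c_1\in W_0$. Every element of $D_0$ has an $f$-predecessor, and $D_1\subseteq B$. So the first two disjuncts of $\prec$ anchor $c_0$ and $c_1$.

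Assume I(i) with $i<N$, and write $\tau=\tau_{i+1}$. All entries of $\tau$ are at most $i$. Let $w$ be the last nonzero position of $\tau_i$, or $w=0$ if $i=1$.

*Step 1: $c_{i+1}$ exists and matches $\tau$.* The axioms give $c_i\in W_w$. So $c_{i+1}$ exists, lies in $B$, and has a $p_v$-successor in $C$ for each $v$. By the digit equations and Lemma 2(b), this successor is $c_{\tau[v]}$.

*Step 2: for $w\le v\le k$, every $d\in D_i$ matches or is below $\tau{\restriction}v$.* We use induction on $v$.

Let $v=w$. If $w=0$, there is nothing to prove. Otherwise $d$ is below $\tau_i$. The position witnessing this is at most $w$, because the later entries of $\tau_i$ are zero. Since $\tau$ agrees with $\tau_i$ before position $w$, and $\tau[w]=\tau_i[w]-1$, the assertion follows.

Now assume the assertion for some $v$ with $w\le v<k$, and let $d\in D_i$. If $d$ is below $\tau{\restriction}v$, it is also below $\tau{\restriction}(v+1)$. Otherwise $d$ matches $\tau{\restriction}v$. Since $D_i\subseteq B$, there is $e\in C$ with $p_{v+1}(d,e)$.

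Suppose $e\in D_i$. Then $e\in B$, and $e$ matches or is below $\tau{\restriction}v$. By (∗), $e\le_v d$, which gives a match of (5). Therefore $e=c_j$ for some $j\le i=\tau[v+1]$. So $d$ matches or is below $\tau{\restriction}(v+1)$.

*Step 3: every $d\in D_{i+1}$ is below $\tau$.* Otherwise $d$ matches $\tau$, by Step 2. By Lemma 2(a), $d$ has an $f$-predecessor $e\in D_i$. Step 2 and (∗) give $e\le_k d$, which is a match of (6).

By Steps 1 and 3 and (∗), every $d\in D_{i+1}$ satisfies $d<_k c_{i+1}$, and hence $c_{i+1}\prec d$. So $c_{i+1}$ is anchored, and I(i+1) holds. ∎

**Proof of the lower bound in Theorem B.** Let $X$ be a language in ACKERMANN, and let $x$ be a word. Counter machines simulate Turing machines with elementary overhead [8]. So we can compute, primitive recursively in $x$, a counter machine $P$ and a number $m$ with the following properties:

- If $x\in X$, then $P$ halts on input 0 within $\mathrm{Ack}(m)$ steps.
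- If $x\notin X$, then $P$ does not halt on input 0.

Take $k=m+1$. Since $F_m(1)\ge m$, we have $F_k(1)=F_m(F_m(1))\geq \mathrm{Ack}(m)$. Lemmas 6, 3 and 1 now give an ALCOIF knowledge base and a CQ that is entailed exactly when $x\in X$. ∎

## 6. Upper bounds for simple roles

We show that every countermodel can be replaced by one that becomes a forest after removing a set of bounded size. The idea of replacing elements that behave like nominals by less constrained substitutes is due to Rudolph and Glimm [14], who obtain the substitutes as limits. We find substitutes inside the given model, by a process whose length can be bounded.

### 6.1 Normal form

A theory in *normal form* has a distinguished set $\Phi$ of role names and consists of the following sentences, where $\varphi$ and $\psi$ contain no quantifiers, constants or equality:

- **(N1)** $\forall x\,\varphi(x)$;
- **(N2)** $\forall xy\,(r(x,y)\to\psi(x,y))$;
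- **(N3)** $\forall x\,(A(x)\to\exists y\,g(x,y))$, with $g\in\Phi$;
- **(N4)** $\mathrm{func}(g)$, for every $g\in\Phi$;
- **(N5)** $\forall x\,(A_o(x)\leftrightarrow x=o)$, for every nominal $o$.

We use the following known reduction.

**Fact.** From a SROIQ or ALCHOIQb ontology $\mathcal O$ one can compute in elementary time a theory $\mathcal O'$ in normal form with two properties. Every model of $\mathcal O$ expands to a model of $\mathcal O'$. Every model of $\mathcal O'$ becomes a model of $\mathcal O$ after enlarging only non-simple roles.

The reduction combines the elimination of transitivity and role chains [6, 7], the naming of subconcepts, and the elimination of number restrictions from [14] and [15, Section 6]. The last step uses fresh functional roles $g_1,\dots,g_m$ for each number restriction:

- $A\sqsubseteq{\le}m\,R.B$ becomes $A(x)\wedge R(x,y)\wedge B(y)\to\bigvee_i g_i(x,y)$.
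- $A\sqsubseteq{\ge}m\,R.B$ becomes $A(x)\to\exists y\,g_i(x,y)$ and $g_i(x,y)\to R(x,y)\wedge B(y)\wedge\bigwedge_{j\ne i}\neg g_j(x,y)$, for all $i$.

The reduction preserves entailment of queries over simple roles, for every ABox.

From now on $\mathcal O$ is in normal form, and we may assume that it has a nominal. We discard ABox facts whose predicate occurs in neither the ontology nor the query. Let $Q$ be a UCQ with at most $n\geq1$ variables per disjunct. Let $\mathcal I$ be a countermodel for $(\mathcal O,\mathcal A)$ and $Q$, with domain $\Delta$.

### 6.2 Stable sets

For $x\in\Delta$ and $g\in\Phi$, let $x\cdot g$ be the $g$-successor of $x$ if there is one, and $x$ otherwise. Extend this notation to $x\cdot w$ for words $w\in\Phi^*$. The *out-neighbours* of $x$ are the elements $x\cdot g$ that differ from $x$.

Let $\mathrm{tp}(x)$ and $\mathrm{tp}(x,y)$ be the atomic types of elements and pairs. They record all unary and binary facts on the given elements, including loops. The *star* of $x$ records:

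- the type $\mathrm{tp}(x)$;
- the types $\mathrm{tp}(x,x\cdot g)$ for all $g\in\Phi$;
- which of the elements $x$ and $x\cdot g$ ($g\in\Phi$) coincide.

For $H\subseteq\Delta$, put $H^+=H\cup\{x\cdot g:x\in H,\ g\in\Phi\}$. Write $x'\preceq^H_m x$ if, for all words $w$ of length at most $m$:

1. $x'\cdot w$ and $x\cdot w$ have the same star;
2. if $x'\cdot w\in H$, then $x'\cdot w=x\cdot w$.

This relation is reflexive and transitive. Also, $x'\preceq^H_{m+1}x$ implies both $x'\preceq^H_m x$ and $x'\cdot g\preceq^H_m x\cdot g$.

Call $H$ **stable** if for every $y\notin H$ there is an element $\rho(y)\notin H^+$ with $\rho(y)\preceq^H_n y$.

Let $D$ be the number of words over $\Phi$ of length at most $n$. The *colour* of $x$ is the list of the stars of $x\cdot w$ for these words $w$. Let $E\geq2$ bound $D$, $|\Phi|+1$, the number of nominals and the number of possible colours. We can take $E$ elementary in $|\mathcal O|+|Q|$. Put
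$$\beta=E^{\mathrm{Ack}(2E+5)}.$$
This number does not depend on $\mathcal A$ or $\mathcal I$.

**Lemma 7.** Some stable set of size at most $\beta$ contains all elements denoted by nominals.

*Proof.* Let $H_0$ be the set of these elements, and put $H_{i+1}=H_i^+$. Then $|H_i|\le E^{i+1}$. Suppose $H_0,\dots,H_{L-1}$ are all unstable. It suffices to show that $L<\mathrm{Ack}(2E+5)$.

For each $i<L$, choose $y_i\notin H_i$ such that no $y\notin H_{i+1}$ satisfies $y\preceq_n^{H_i}y_i$. For $i<j<L$ we have $y_j\notin H_{i+1}$. Therefore:

> **(†)** If $i<j<L$ and $y_i,y_j$ have the same colour, then some word $w$ of length at most $n$ satisfies $y_j\cdot w\in H_i$ and $y_j\cdot w\neq y_i\cdot w$.

A *box* consists of a colour and a partial map $\mu$ from the $D$ words to $\Delta$. It *contains* those $y$ of its colour that satisfy $y\cdot w=\mu(w)$ wherever $\mu$ is defined. Its *dimension* is the number of words on which $\mu$ is undefined.

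We construct finite multisets $\mathcal B_0,\dots,\mathcal B_L$ of boxes such that $\mathcal B_i$ covers $\{y_j:i\le j<L\}$. Let $\mathcal B_0$ have one box for each colour, with the empty map.

Given $\mathcal B_i$, choose a box in it that contains $y_i$. Replace this box by all boxes obtained by defining $\mu$ on one further word, with a value in $H_i$. A box of dimension 0 is simply removed. Call the result $\mathcal B_{i+1}$.

To check coverage, let $y_j$ with $j>i$ lie in the removed box. The word given by (†) is outside the domain of $\mu$, because $y_i$ lies in the same box. So one of the new boxes contains $y_j$.

Let $m_i\in\mathbb N^{D+1}$ count the boxes of $\mathcal B_i$ by dimension, with the highest dimension first. Then
$$m_0>_{\rm lex}m_1>_{\rm lex}\dots>_{\rm lex}m_L.$$
We have $|\mathcal B_0|\le E$ and $|\mathcal B_{i+1}|\le|\mathcal B_i|+E^{i+2}$. With $t=E+i$, every entry of $m_i$ is therefore at most
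$$E^{i+2}\le t^t\le 2^{2^t}\le F_3(t).$$

It remains to bound the length of this controlled descending sequence. The argument is standard (compare [2]). We claim that if $m_i,\dots,m_j$ agree outside their last $r$ coordinates, then
$$E+j<F_{2r+3}(E+i).$$

For $r=0$ we have $i=j$, and the claim holds. For the step from $r$ to $r+1$, put $e=2r+3$, $t=E+i$ and $T=F_3(t)$. The first of the last $r+1$ coordinates starts at a value at most $T$ and never increases. So the interval splits into at most $T+1$ intervals to which the induction hypothesis applies. Hence
$$E+j<F_e^{\,T+1}(t)\le F_{e+1}(T)\le F_{e+1}(F_{e+1}(t))\le F_{e+2}(t).$$

This proves the claim. Taking $r=D+1$ gives $L<F_{2D+5}(E)\le \mathrm{Ack}(2E+5)$. ∎

### 6.3 Unravelling around a stable set

Fix $H$ as in Lemma 7, together with a function $\rho$ witnessing stability. Write $\preceq_m$ for $\preceq_m^H$. Let $G$ be the union of $H$ and the set of elements named in $\mathcal A$. We call $G$ the *core*.

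**Lemma 8.** There is a countermodel $\mathcal J$ that consists of $\mathcal I{\restriction}G$ together with a tree of new elements, of branching degree at most $|\Phi|$, below each core element. A new element is related by roles only to itself, its parent, its children and elements of $H$.

*Proof.* **Construction.** Every element $u$ of $\mathcal J$ gets a label $\lambda(u)\in\Delta$, and its type is $\mathrm{tp}(\lambda(u))$. Core elements are their own labels.

Every new element $v$ is created by its parent $u$ for some out-neighbour $y_v=\lambda(u)\cdot g_v$ of $\lambda(u)$, where $g_v\in\Phi$ and $y_v\notin H$. We set
$$\lambda(v)=\rho(y_v),\qquad \mathrm{tp}^{\mathcal J}(u,v)=\mathrm{tp}^{\mathcal I}(\lambda(u),y_v).$$
This is consistent because $\lambda(v)$ and $y_v$ have the same star. Note that $\lambda(v)\notin H^+$.

If $y_v\cdot h=\lambda(u)$ for some $h\in\Phi$, call $y=\lambda(v)\cdot h$ the *backward neighbour* for $v$. By equality of stars, $y$ is an out-neighbour of $\lambda(v)$, it does not depend on the choice of $h$, and
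$$\mathrm{tp}^{\mathcal I}(\lambda(v),y)=\mathrm{tp}^{\mathcal I}(y_v,\lambda(u))=\mathrm{tp}^{\mathcal J}(v,u).$$
In particular $y\cdot g_v=\lambda(v)$. Since $\lambda(v)\notin H^+$, a backward neighbour never lies in $H$.

Start with $\mathcal I{\restriction}G$ and process the elements level by level. For an element $v$ and each out-neighbour $y$ of $\lambda(v)$, choose a *representative* of $y$ at $v$:

1. If $v\in G$ and $y\in G$, the representative is $y$.
2. If $v$ is new and $y\in H$, it is $y$. Set $\mathrm{tp}^{\mathcal J}(v,y)=\mathrm{tp}^{\mathcal I}(\lambda(v),y)$.
3. If $v$ is new and $y$ is its backward neighbour, it is the parent of $v$.
4. Otherwise $y\notin H$, and the representative is a new child of $v$ created for $y$.

No other role facts hold in $\mathcal J$.

No pair receives two types. That could happen only in case 2, with $y$ equal to the parent $u$ of $v$. Write $y=\lambda(v)\cdot h$. Since $y\in H$ and $\lambda(v)\preceq_1 y_v$, we would have $y_v\cdot h=y=\lambda(u)$. Then $y$ would be a backward neighbour lying in $H$, which is impossible.

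In all four cases, the representative $v'$ satisfies
$$\mathrm{tp}^{\mathcal J}(v,v')=\mathrm{tp}^{\mathcal I}(\lambda(v),y).\tag{7}$$

**$\mathcal J$ is a model.** The ABox holds in the core. Every element, and every pair related by a role, has a type realized in $\mathcal I$. So (N1) and (N2) hold. Labels of new elements lie outside $H$, so (N5) holds. Loops are copied from labels, and together with (7) this gives (N3).

For (N4), suppose $g(v,v')$ holds in $\mathcal J$, with $g\in\Phi$ and $v\ne v'$. We claim that $v'$ is a representative at $v$. There are four possibilities.

- Both elements lie in $G$. Then case 1 applies.
- The pair was linked when $v$ was processed, in case 2 or 4. Then $v'$ is a representative by definition.
- The element $v'$ is the parent of $v$. Then $y_v\cdot g=\lambda(v')$, so case 3 applies.
- The pair was linked in case 2 when $v'$ was processed. Then $v\in H$ and $\lambda(v')=v\cdot g\in H^+$, which is impossible for a new element $v'$.

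By (7), $v'$ therefore represents a $g$-successor of $\lambda(v)$. The element $\lambda(v)$ has at most one $g$-successor. Each out-neighbour has one representative at $v$, and loops are copied from labels. So $v$ has at most one $g$-successor.

**$\mathcal J$ has no match of $Q$.** Let $X$ be a set of at most $n$ elements of $\mathcal J$. It suffices to find a homomorphism $\eta:\mathcal J{\restriction}X\to\mathcal I$. Let $\eta$ be the identity on $X\cap G$.

Split $X\setminus G$ into connected components under the parent–child relation. No role fact links two different components. Let $Y$ be a component, with top element $v_0$. Define
$$\eta(v_0)=y_{v_0},\qquad \eta(v)=\eta(u)\cdot g_v\quad\text{for }v\in Y\text{ with parent }u\in Y.$$

We claim that $\lambda(v)\preceq_{n-d}\eta(v)$ whenever $v\in Y$ lies $d$ levels below $v_0$. For $d=0$ this is the defining property of $\rho$. For $d>0$, the induction hypothesis for the parent $u$ gives
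$$\lambda(v)\ \preceq_n\ y_v=\lambda(u)\cdot g_v\ \preceq_{n-d}\ \eta(u)\cdot g_v=\eta(v).$$

Since $d\le n-1$, we have $\lambda(v)\preceq_1\eta(v)$ for all $v\in Y$. We now check each kind of fact that involves $Y$.

- The elements $\lambda(v)$ and $\eta(v)$ have the same star. So $\eta$ preserves the type of $v$, and the type of each pair formed by $v$ and a child of $v$ in $Y$.
- Suppose $v$ is linked in case 2 to $y=\lambda(v)\cdot h\in H$. Then $\eta(v)\cdot h=y$, and equality of stars shows that $\mathrm{tp}^{\mathcal I}(\eta(v),y)=\mathrm{tp}^{\mathcal J}(v,y)$.
- Suppose the parent $u$ of $v_0$ lies in $X$. Then $u\in G$, and $\mathrm{tp}^{\mathcal J}(u,v_0)=\mathrm{tp}^{\mathcal I}(u,y_{v_0})=\mathrm{tp}^{\mathcal I}(\eta(u),\eta(v_0))$.

Thus $\eta$ is a homomorphism. ∎

### 6.4 Proof of the upper bound in Theorem B

By Lemmas 7 and 8, if there is a countermodel, then there is one of the shape in Lemma 8 whose core has at most $\beta+|\mathrm{ind}(\mathcal A)|$ elements. Enumerate all such cores, together with the interpretations of individual names in them.

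For a fixed core, a structure of this shape is encoded by a labelled forest of bounded degree. The label of a new element gives its own type and its pair types with its parent and with each core element. All relations of the structure are definable in monadic second-order logic over this encoding.

So the existence of a countermodel with that core is expressed by a monadic second-order sentence over trees, computable in time elementary in the size of the core and the input. Its satisfiability is decided by Rabin's procedure [12], which is primitive recursive.

The total time is primitive recursive in $\beta$ and the input size. Hence the problem is in ACKERMANN. ∎

### 6.5 Proof of Theorem C

Hardness for coNP holds already for ALC [16]. For membership, fix $\mathcal O$ and $Q$, so that $\beta$ is a constant.

A *piece* is a countable structure with a list of at most $\beta+1$ *boundary* elements. Its other elements are *inner*. We require that (N1) and (N2) hold throughout the piece, and that each inner element satisfies (N3) and (N4) and lies in no $A_o$.

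The *profile* of a piece records:

1. the structure induced on the boundary;
2. for each boundary element and each $g\in\Phi$, whether the element has zero, one, or more inner $g$-successors;
3. all pairs $(q',\mu)$ in which $q'$ is a set of atoms of a disjunct of $Q$, and $\mu$ is a partial map from its variables to the boundary that extends to a match of $q'$ sending all other variables to inner elements.

There are finitely many possible profiles. Those realized by some piece form a fixed finite table, which we build into the algorithm.

Given $\mathcal A$, the algorithm guesses a core with at most $\beta+|\mathrm{ind}(\mathcal A)|$ elements, including an interpretation of the individual names. It also guesses at most that many profiles from the table, each with an embedding of its boundary as an induced substructure of the core.

Consider the structure obtained by gluing pieces with these profiles to the core. The core and item 2 determine, in polynomial time, whether it is a model of $(\mathcal O,\mathcal A)$.

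To test whether a disjunct of $Q$ has a match, try all ways of assigning each variable either to a core element or to the interior of one of the pieces. There are polynomially many such assignments. Atoms whose variables all go to the core are checked there. Every other atom must lie within a single piece, and the atoms belonging to each piece are checked together using item 3.

The algorithm accepts if the glued structure is a model with no match of $Q$. Acceptance therefore implies non-entailment.

Conversely, the countermodel of Lemma 8 arises in this way. For each $a\in G$, take the piece with boundary $H\cup\{a\}$ whose inner elements are the descendants of $a$. So non-entailment is in NP. ∎

## 7. Concluding remarks

Theorem A also shows that ALCOIF has undecidable entailment, over arbitrary models, for CQs with path atoms $s^+(x,y)$. To see this, delete all axioms and facts that mention $t$, and read $t$ as $s^+$ in the query. The proof of (R1) uses only that $t$ is transitive and contains $s$, and the intended model has $t=s^+$.

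The lower bound of Theorem B also holds over finite models, because the intended countermodels in Section 5 are finite.

Two neighbouring cases are not settled here. One is SOIF, which has transitive roles but no role inclusions. The other is the decidability of finite-model entailment for ALCOIF.
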